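\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\cod}{\operatorname{cod}}
\newcommand{\dl}{\operatorname{dl}}
\newcommand{\hts}{\operatorname{ht}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Syl}{\operatorname{Syl}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Alt}{\mathsf{A}}
\newcommand{\Sym}{\mathsf{S}}
\newcommand{\cE}{\mathcal{E}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\numberwithin{equation}{section}

\begin{document}

\title[Heights and derived length]{The number of character heights bounds the derived length of a defect group}
\author{Claude}
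\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be a $p$-block of a finite group whose irreducible characters have $k$ different heights. We prove that the defect groups of $B$ have derived length at most $Ck^2$, where $C$ is an absolute constant. The existence of a bound in terms of $k$ was conjectured by A. Moret\'o in 2003. We deduce results on the number of $p$-parts of character degrees and codegrees.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, groups are finite, $p$ is a prime and blocks are $p$-blocks. If $B$ is a block of $G$ with defect group $D$, the height of $\chi\in\Irr(B)$ is the integer $h\geq0$ such that $\chi(1)_p=p^h|G:D|_p$. We write $\hts(B)$ for the set of heights in $B$ and $\dl(D)$ for the derived length of $D$.

Brauer's height zero conjecture, now a theorem \cite{km,mnst,ruh}, says that $D$ is abelian if and only if $|\hts(B)|=1$. Taketa's theorem says that $\dl(D)\leq|\hts(B)|$ when $G$ is a $p$-group. In 2003, Moret\'o \cite{mor} conjectured that $\dl(D)$ is bounded in terms of $|\hts(B)|$ for every block of every group. This is Conjecture 4.5(3) of his recent survey \cite{sur}. Our main result proves it.

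\begin{thmA}
There is an absolute constant $C$ such that, for every prime $p$ and every $p$-block $B$ of a finite group, with defect group $D$,
$$\dl(D)\leq C\,|\hts(B)|^2.$$
\end{thmA}

The proof uses the classification of finite simple groups, but not the height zero theorem. Moret\'o also expects the true bound to be logarithmic. We do not prove that; it is open even for $p$-groups.

Applying Theorem A to the principal block settles a second conjecture from \cite{mor}, which is Conjecture 4.2(3) of \cite{sur}.

\begin{corB}
Let $P\in\Syl_p(G)$. If the irreducible character degrees of $G$ have $k$ different $p$-parts, then $\dl(P)\leq Ck^2$.
\end{corB}

There is also a relative version. For $k=1$, the theorem of Gluck and Wolf \cite{gw} and Navarro and Tiep \cite{nt} gives the sharp conclusion that the Sylow subgroups are abelian.

\begin{corC}
Let $N\trianglelefteq G$ and $\theta\in\Irr(N)$. Suppose that the numbers $(\chi(1)/\theta(1))_p$, for $\chi\in\Irr(G|\theta)$, take $k$ different values, one of which is $1$. Then the Sylow $p$-subgroups of $G/N$ have derived length at most $Ck^2$.
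\end{corC}

Our starting point was the paper \cite{mr} of Moret\'o and Rizo. They proved that every group has an irreducible character of $p'$-degree with kernel in $O_{p',p}(\Sol(G))$, where $\Sol(G)$ is the solvable radical. They used this to bound $|G:O_{p',p}(\Sol(G))|_p$ by the largest $p$-part of the codegrees $\cod(\chi)=|G:\Ker\chi|/\chi(1)$. Combining their theorem with ours, we can use the number of $p$-parts instead of their size.

\begin{corD}
If the codegrees of $G$ have $k$ different $p$-parts, then the Sylow $p$-subgroups of $G/O_{p',p}(\Sol(G))$ have derived length at most $C'k^2$, where $C'$ is an absolute constant.
\end{corD}

A bound as in Corollary B was known for solvable groups \cite{mor04}. Both conjectures had been treated for symmetric and general linear groups \cite{mor,gms}. For $p$-solvable groups, Gluck and Wolf \cite{gw} bounded $\dl(D)$ in terms of the largest height.

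We prove Theorem A by constructing a new block whose heights are heights of $B$, whose defect group has lost only $O(|\hts(B)|)$ in derived length, and which is too small to contain the largest height of $B$. Sections 2 and 3 control the loss in derived length. Sections 4 and 5 control the order of the new defect group. The use of orbits on modules and on colorings to produce heights goes back to \cite{gw} and \cite{mw}, and was developed for nonsolvable groups in \cite{nt} and \cite{mnst}. Orbits do not account for large alternating composition factors, which we handle by a separate result, Theorem \ref{alt}.

\section{Kernels and heights}

We follow \cite{isa} for characters and \cite{nav} for blocks. Let $v$ be the $p$-adic valuation. For a group $G$ we put $v(G)=v(|G|)$, and $d(\chi)=v(G)-v(\chi(1))$ is the defect of $\chi\in\Irr(G)$. The product of the components of $G$ is $E(G)$. The word \emph{bounded} means bounded by an absolute constant, and $c_1,c_2,\dots$ are absolute constants. We use freely that $\Out(L)$ is solvable of bounded derived length if $L$ is quasisimple, and that solvable linear groups of bounded degree have bounded derived length.

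Our first lemma carries Taketa's argument over to blocks. Compare \cite{ik} and \cite{mor04} for degrees, and \cite{mur} for heights over normal subgroups.

\begin{lem}\label{taketa}
If $B$ is a block of $G$, then $\dl(O_p(G))\leq|\hts(B)|$.
\end{lem}

\begin{proof}
Let $D$ be a defect group of $B$. For a normal $p$-subgroup $N>1$ of $G$, let $p^{m(N)}$ be the least degree of a character $\psi\in\Irr(D)$ with $N\not\leq\Ker\psi$. We claim that $m(N)$ is the least height of a character $\chi\in\Irr(B)$ with $N\not\leq\Ker\chi$.

Let $U$ be a lattice affording such a $\chi$, over a sufficiently large complete discrete valuation ring, and let $P\in\Syl_p(G)$. Since $U$ is relatively $D$-projective, Green's indecomposability theorem shows that each indecomposable summand of $U_P$ is induced from a lattice $Y$ for some $Q=P\cap D^g$. Now $N\leq Q$ has no nonzero fixed vectors on $U$, so it has none on $Y$ or on the lattice induced from $Y$ to $D^g$. Hence $p^{m(N)}$ divides $|D^g:Q|\operatorname{rank}Y$. Thus $p^{m(N)}|G:D|_p$ divides $\chi(1)$.

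Conversely, let $\psi$ be as above, of degree $p^{m(N)}$. Let $b$ be a block of $DC_G(D)$ with defect group $D$ and $b^G=B$. By Theorem 9.12 of \cite{nav}, some $\xi\in\Irr(b)$ has height $m(N)$ and restricts to a multiple of $\psi$. By Corollary 6.4 of \cite{nav}, the degree of the $B$-part of $\xi^G$ has the same $p$-part as $\xi^G(1)$. So some constituent $\chi\in\Irr(B)$ of $\xi^G$ has height at most $m(N)$, and $N\not\leq\Ker\chi$. The claim follows.

It now suffices to see that $m(N')>m(N)$ if $N'>1$. Let $\psi\in\Irr(D)$ with $N'\not\leq\Ker\psi$, and write $\psi=\lambda^D$ with $\lambda$ a linear character of $T\leq D$. Then $N\not\leq T$. Hence some irreducible constituent of $(1_T)^D$ is nontrivial on $N$, and its degree is less than $|D:T|=\psi(1)$.
\end{proof}

The next lemma is our source of new blocks.

\begin{lem}\label{triple}
Let $N\trianglelefteq G$ and $\theta\in\Irr(N)$, and let $\mathcal H=\{v(\chi(1)/\theta(1))\mid\chi\in\Irr(G|\theta)\}$. If $0\in\mathcal H$, then some group has a block $B'$ with $\hts(B')\subseteq\mathcal H$ whose defect groups are isomorphic to the Sylow $p$-subgroups of $G/N$.
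\end{lem}

\begin{proof}
Since $0\in\mathcal H$, the stabilizer $G_\theta$ has $p'$-index and the cohomology class of $(G_\theta,N,\theta)$ has $p'$-order. So this character triple is isomorphic to a triple $(H,Z,\lambda)$ with $Z$ a central $p'$-subgroup. By the Clifford correspondence, $\mathcal H=\{v(\xi(1))\mid\xi\in\Irr(H|\lambda)\}$. Let $B'$ be the block of a character of $p'$-degree over $\lambda$. It has maximal defect, and all its characters lie over $\lambda$.
\end{proof}

\section{Quasisimple groups}

Here we find many heights in blocks of quasisimple groups, keeping control of automorphisms. The facts that we use on partitions and bar partitions can be found in \cite{ols}. We write $\chi^\pi$ for the character of a symmetric group labeled by $\pi$.

\begin{lem}\label{sym}
If $0\leq h\leq\log_pw-2$ is an integer, then $v(\chi^\pi(1))=h$ for some partition $\pi$ of $w$.
\end{lem}

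\begin{proof}
We may assume that $h>0$. Let $w=\sum_{i=0}^ta_ip^i$ in base $p$, with $a_t\neq0$. If the $p^i$ cores in row $i$ of the $p$-core tower of $\pi$ have total size $b_i$, then $v(\chi^\pi(1))=\sum(b_i-a_i)/(p-1)$. Every tower with $\sum b_ip^i=w$ occurs. Take $b_t=a_t-1$, $b_i=a_i+p-1$ for $t-h<i<t$, $b_{t-h}=a_{t-h}+p$, and $b_i=a_i$ otherwise. This is possible because $2p-1\leq p^i$ for $i\geq2$.
\end{proof}

Let $L$ be quasisimple with $Z(L)$ a $p'$-group, let a $p$-group $P$ act on $L$, and put
$$L_P=(L\rtimes P)/O_p(L\rtimes P).$$
The centralizer of $L$ in $L\rtimes P$ is $Z(L)\times O_p(L\rtimes P)$. Thus $L\trianglelefteq L_P$ and $L_P/L$ embeds in $\Out(L)$. If $\beta\in\Irr(L_P)$ lies over $\alpha\in\Irr(L)$, we consider the interval
$$I(\beta)=[v(\alpha(1)),\,v(\beta(1))].$$
Its length is at most $v(\Out(L))$.

\begin{thm}\label{qs}
In this situation, let $b$ be a $P$-invariant block of $L$ with defect group $Q$. Then there are $\beta_1,\dots,\beta_m\in\Irr(L_P)$, lying over characters of $b$, such that the intervals $I(\beta_i)$ are pairwise disjoint and $\dl(Q)\leq c_1m$.
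\end{thm}

\begin{proof}
If $\dl(Q)$ is bounded, we can take $m=1$. So we may assume that $L/Z(L)$ is alternating of degree $n\geq9$ or classical of (untwisted) rank $n\geq9$.

Suppose first that $L/Z(L)=\Alt_n$. Then $b$ is covered by a block of $\Sym_n$ or, for $p$ odd, by a spin block of a double cover of $\Sym_n$. Let $w$ be its weight, which we may assume is positive. Then $Q$ embeds in $\Sym_{pw}$ (see \cite{cab} for spin blocks), so $\dl(Q)\leq1+\log_pw$. For each partition $\pi$ of $w$, take a character in this block whose $p$-quotient, or $p$-bar quotient, has $\pi$ as one of its ordinary partitions and is otherwise empty. By the hook and bar formulas, its degree has valuation $x+v(\chi^\pi(1))$, with $x$ independent of $\pi$. Restricting to $L$ and passing to $L_P$ changes this by at most $1$. Lemma \ref{sym} now gives the result.

From now on $L=G/Z_0$, where $G=\mathbf G^F$ is simply connected of classical type over $\mathbb F_q$ and $O_p(Z(G))\leq Z_0\leq Z(G)$. We refer to \cite{gm} for Lusztig series and Jordan decomposition.

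Suppose that $p$ divides $q$. We may assume that $Q>1$. By \cite{hum}, $\Irr(b)$ consists of all the characters of $G$ over some $\zeta\in\Irr(Z(G))$, except the Steinberg character. Also $\dl(Q)\leq n$. There is an $F$-stable standard Levi subgroup $\mathbf M$ whose derived subgroup has type $A_{n-2}$ and meets $Z(\mathbf G)$ trivially. So $\zeta$ extends to a character of $\mathbf M^F/[\mathbf M,\mathbf M]^F$. This corresponds to an element $s\in Z(\mathbf M^*)^F$, and $\cE(G,s)$ lies over $\zeta$. The group $C^\circ_{\mathbf G^*}(s)$ has an $F$-stable classical component of rank $r\geq n-2$. For $1\leq i<r/2$, this component has a unipotent character whose degree has $p$-part $q^i$ or $q^i/2$. According to the type, its label is
$$(r+1-i,i),\qquad\binom{0\ \ r+1-i}{i},\qquad\binom{r-i}{i}\qquad\text{or}\qquad\binom{i\ \ r-i}{-}$$
(see 13.8 of \cite{car}). By Jordan decomposition, the same $p$-parts occur in $\Irr(b)$. As $|\Out(L)|_p\leq q$, the values of $i$ divisible by $3$ give disjoint intervals, and we are done.

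Finally, suppose that $p$ does not divide $q$. Choose a regular embedding $G\leq\tilde G$ to which the group $\Gamma$ of field and graph automorphisms extends. Then $P$ acts on $\tilde G$ through $\Aut(G)=\tilde G\Gamma/Z(\tilde G)$, and $\Gamma$ has a cyclic subgroup of index at most $2$. Let $\hat b$ be the block of $G$ containing $\Irr(b)$, and let $\tilde b$ be a block of $\tilde G$ covering $\hat b$. It meets a unique series $\cE(\tilde G,s)$ with $s$ a $p'$-element. The centralizer $\mathbf C$ of $s$ in the dual group is connected, with components of classical type.

Let $e$ be the order of $q$ modulo $p$, or modulo $4$ if $p=2$. We use the known description of the blocks of classical type (see \cite{ce94,ce99,eng}, and Section 4.7 of \cite{gm} for the compatibility of Jordan decomposition with Lusztig induction). There is an $e$-Harish-Chandra series $\cE$ of unipotent characters of $\mathbf C^F$, with relative Weyl group $W$, such that the following hold.
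\begin{enumerate}
\item[(i)] If $p$ is odd, then $\Irr(\tilde b)\cap\cE(\tilde G,s)$ corresponds to $\cE$ under Jordan decomposition. If $p=2$, then $\cE(\tilde G,s)\subseteq\Irr(\tilde b)$ and $\cE$ is the series of the trivial character.
\item[(ii)] A defect group of $\tilde b$ has an abelian normal subgroup whose quotient embeds in $W$.
\end{enumerate}

By \cite{bmm} (see also Section 4.6 of \cite{gm}), $\cE$ is parametrized by $\Irr(W)$. The character $\psi$ labeled by $\varphi$ has degree $yf_\varphi(q)$, where $y$ is independent of $\varphi$, the rational function $f_\varphi\in\mathbb Q(X)$ has zeros and poles only at $0$ and at roots of unity, and $f_\varphi(\zeta)=\pm\varphi(1)$ for every primitive $e$th root of unity $\zeta$. Choose such a $\zeta\in\mathbb Z_p$ with $v(q-\zeta)>1/(p-1)$. Then $v(q-\omega)=v(\zeta-\omega)$ for every root of unity $\omega\neq\zeta$, so
\begin{equation}\label{deg}
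v(\psi(1))=v(y)+v(\varphi(1)).
\end{equation}

Let $j$ run over the $F$-orbits of simple components of $\mathbf C$. Then $\cE=\prod\cE_j$ and $W=\prod W_j$. Each $W_j$ is a reflection group $G(l_j,1,w_j)$ or $G(l_j,2,w_j)$, and $\cE_j$ is labeled by multipartitions of $w_j$, which are the quotients of its partitions or symbols. Put $w=\max w_j$. By (ii), we may assume that $w>0$, and $\dl(Q)\leq2+\log_pw$.

Let $A$ be the stabilizer of $\tilde b$ in $O_{p'}(\Irr(\tilde G/G))\rtimes\Gamma$. Jordan decomposition is equivariant for automorphisms and for multiplication by linear characters (Theorem 3.1 of \cite{cs} and Theorem 4.7.1 of \cite{gm}). By (i), $A$ acts on $\cE$, permuting the factors $\cE_j$. The stabilizer of $j$ acts through field automorphisms and ordinary graph automorphisms of order at most $2$, since the automorphisms of the root system of $\mathbf G$ are signed permutations. So it fixes every member of $\cE_j$ that is not labeled by a degenerate symbol (Theorem 2.5 of \cite{mal}). If $w_j=0$, it fixes the only member of $\cE_j$. If $w_j>0$, then a symbol with quotient $(\pi,\emptyset,\dots,\emptyset)$ is not degenerate, and this label gives a character of $W_j$ of degree $\chi^\pi(1)$.

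Take an $A$-orbit of factors with $w_j=w$, say of length $u$. Use $(\pi,\emptyset,\dots,\emptyset)$ on this orbit and a fixed $A$-invariant choice on the other factors. By \eqref{deg}, we obtain $A$-invariant characters $\chi_\pi\in\Irr(\tilde b)\cap\cE(\tilde G,s)$ with
$$v(\chi_\pi(1))=x+u\,v(\chi^\pi(1)),$$
where $x$ is independent of the partition $\pi$ of $w$. The blocks of $\tilde G$ covering $\hat b$ form one orbit under $O_{p'}(\Irr(\tilde G/G))$, so $(\chi_\pi)_G$ is $P$-invariant.

Write $\chi=\chi_\pi$. If $\lambda\in\Irr(\tilde G/G)$ and $\lambda\chi$ lies in the series of a $p'$-element, then $\lambda$ has $p'$-order. Since $\chi_G$ is multiplicity-free, it follows that it has a $p'$-number of constituents. The same is true of those in $\hat b$, so $P$ fixes one of these, say $\alpha$, and $v(\alpha(1))=v(\chi(1))$. Let $G_1/G\in\Syl_p(\tilde G/G)$. Then $\chi_{G_1}$ has a unique constituent $\alpha_1$ over $\alpha$, and $\alpha_1$ extends $\alpha$. All characters of $\tilde G$ over $\alpha$ in series of $p'$-elements have the same restriction to $G_1$. Hence $\alpha_1$ is $P$-invariant. It is also trivial on $O_p(Z(\tilde G))$, because $s$ is a $p'$-element. Thus $\alpha\in\Irr(b)$, and $\alpha_1$ is a character of $L_1=G_1/Z_0O_p(Z(\tilde G))$. Note that $O_p(L_1)=1$.

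Let $P_0$ be the kernel of $P\to\Gamma$, and choose $P_1/P_0$ cyclic with $|P:P_1|\leq2$. As $P_0$ induces inner automorphisms on $L_1$, the group $(L_1\rtimes P_1)/O_p(L_1\rtimes P_1)$ is a cyclic extension of $L_1$, and $\alpha_1$ extends to it. This gives an extension of $\alpha$ to $L\rtimes P_1$. It is trivial on $O_p(L\rtimes P)$, which lies in $L\rtimes P_0$ and centralizes $L$. Inducing, we find $\beta\in\Irr(L_P|\alpha)$ with $\beta(1)\leq2\alpha(1)$. So $I(\beta)$ starts at $v(\chi_\pi(1))$ and has length at most $1$. Lemma \ref{sym} completes the proof.
\end{proof}

\section{Alternating composition factors}

We show next that large alternating composition factors of $G/N$ force large $p$-parts over every invariant character of $N$. We need two properties of $\Alt_n$.

\begin{lem}\label{an}
There is an integer $c_2\geq9$ such that the following hold whenever $v(n!)>c_2$.
\begin{enumerate}
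\item[(a)] Each irreducible character of $Z(2.\Alt_n)$ lies under some $\alpha\in\Irr(2.\Alt_n)$ with $v(\alpha(1))\geq v(n!)/4$.
\item[(b)] Let $\Alt_n$ act on a finite affine space over a prime field. Suppose that the module $A$ of translations is semisimple with no trivial constituent. Then some point stabilizer $J$ is $\Alt_n$ or $\Alt_{n-1}$, or satisfies $v(J)\leq v(n!)/2$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\lfloor n/p\rfloor\leq v(n!)<2n/p$, we may assume that $n/p$ is large.

(a) For the trivial character, take the largest $p$-core of the form $(j(p-1),\dots,2(p-1),p-1)$ and size at most $n$. For the faithful character and $p$ odd, use the $p$-bar cores $(1+(j-1)p,\dots,1+p,1)$ instead. In both cases $j=O(\sqrt{n/p})$. Lengthen the first row to reach size $n$. The hook or bar lengths in the other rows are prime to $p$, and those in the first row are distinct and at most $3jp$. So the degree has valuation at least $v(n!)-6j$, which is enough. For the faithful character and $p=2$, use a basic spin character, of degree $2^{\lfloor n/2\rfloor-1}$.

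(b) Let $r$ be the characteristic. Suppose that every constituent of $A$ is the fully deleted permutation module. Let $n'=n$ if $r\nmid n$ and $n'=n-1$ otherwise. Then $A$, restricted to $\Alt_{n'}$, is a summand of a sum of natural permutation modules. By Shapiro's lemma $H^1(\Alt_{n'},A)=0$, so $\Alt_{n'}$ fixes a point.

Otherwise, $\dim A\geq n^2/5$ by \cite{jam}. An element $x\in\Alt_n$ moving $s\geq n/4$ letters has at least $s!/(2s^{s/2})$ conjugates. By \cite{ls}, every element of a simple group $S$ is a product of $O(\log|S|/\log|x^S|)$ conjugates of $x\neq1$. As $\Alt_n$ is $2$-generated, a bounded number $t$ of conjugates of $x$ generate it. Therefore $x$ fixes a proportion of at most $|A|^{-1/t}$ of the points. Since $n!\,2^{-n^2/5t}<1$, some point stabilizer $J$ contains no such $x$. An average element of a permutation group moves at least half of the letters moved by the group. So $J$ moves fewer than $n/2$ letters, and $v(J)\leq v(n!)/2$.
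\end{proof}

Put $\mu(\Alt_n)=\frac14\max\{0,v(n!)-c_2\}$ for $n\geq5$, and $\mu(S)=0$ for all other simple groups $S$, abelian or not. For any group $G$, let $\mu(G)$ be the sum of $\mu$ over its composition factors, with multiplicity, and let
$$\nu(G)=v(G)-\mu(G)\geq0.$$
Both functions are additive in extensions. The reduction to simple groups in the next proof follows the analysis of first cohomology in \cite{ag}.

\begin{lem}\label{stab}
Let $H$ act on a nonempty finite set $X$, and suppose that its image normalizes a transitive solvable group $A$ of permutations of $X$. Then $\nu(H_x)\leq\nu(H)$ for some $x\in X$.
\end{lem}

\begin{proof}
We use induction on $|H|+|X|$. We may assume that $H$ is faithful and fixes no point. If $HA$ is imprimitive, we apply induction to $H$ on a system of blocks, and then to the stabilizer of the resulting block on that block. So we may assume that $HA$ is primitive. Replace $A$ by a minimal normal subgroup of $HA$ contained in it and repeat this step. We may thus assume that $A$ is a regular elementary abelian $r$-group on which $H$ acts irreducibly. If $A\leq H$, then $H_x\cong H/A$ and we are done. So $H\cap A=1$, and $H$ is faithful on $A$.

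Let $M$ be a minimal normal subgroup of $H$. Then $C_A(M)=1$. A fixed point of $M$ would be unique, and so fixed by $H$. Hence $M$ fixes no point. In particular, $M$ is neither an $r$-group nor an $r'$-group, so $M=S_1\times\dots\times S_t$ with the $S_i$ nonabelian simple.

Recall that $H^1(U_1\times U_2,V)=0$ if $V$ is an irreducible module on which both $U_1$ and $U_2$ act nontrivially. The $M$-module $A$ is semisimple, its constituents are conjugate, and $H^1(M,A)\neq0$. So exactly one $S_i$ acts nontrivially on each constituent. It follows that $A=\prod A_i$ with $A_i=[A,S_i]$, and $X=\prod X_i$, where $X_i$ is the set of orbits of $\prod_{j\neq i}A_j$. Here $X_i$ is an affine space over $A_i$, and $N_H(S_i)$ is irreducible on $A_i$.

The perfect groups $S_j$ with $j\neq i$ act on $X_i$ by translations, and so trivially. Hence $S_i$ fixes no point of $X_i$. If $C_H(S_i)$ acted nontrivially on $A_i$, then it would have no nontrivial fixed element there, and $H^1(S_i\times C_H(S_i),A_i)$ would vanish. So $C_H(S_i)$ acts on $X_i$ by translations commuting with $S_i$, that is, trivially. Thus $N_H(S_i)$ induces a solvable group on the set of $S_i$-orbits in $X_i$.

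Some $S_1$-orbit in $X_1$ has stabilizers $J$ with $\nu(J)\leq\nu(S_1)$. This is clear if $\mu(S_1)=0$, and follows from Lemma \ref{an}(b) otherwise. Let $Y_1$ be the set of $N_H(S_1)$-conjugates of this orbit, and define $Y_i$ by conjugation. Induction applies to $H/M$ acting on $\prod Y_i$, and gives a point $y$ with $\nu(H_y/M)\leq\nu(H/M)$. Now $y$ is an $M$-orbit in $X$. For $x\in y$ we have $H_y=MH_x$, so
$$\nu(H_x)=\nu(M_x)+\nu(H_y/M)\leq\nu(M)+\nu(H/M)=\nu(H).\qedhere$$
\end{proof}

\begin{thm}\label{alt}
Let $N\trianglelefteq G$ and $\theta\in\Irr(N)$. Then there is $\chi\in\Irr(G|\theta)$ with $d(\chi)\leq d(\theta)+\nu(G_\theta/N)$.
\end{thm}

\begin{proof}
We use induction on $|G:N|$. The Clifford correspondence preserves defects, and isomorphisms of character triples preserve $d(\chi)-d(\theta)$. So we may assume that $N<G$ is central. Let $M/N$ be a chief factor of $G$. We look for a nonempty $G$-invariant set $X\subseteq\Irr(M|\theta)$ to which Lemma \ref{stab} applies, and whose members have defect at most $d(\theta)+\nu(M/N)$.

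If $M/N$ is abelian, take $X=\Irr(M|\theta)$, on which $\Irr(M/N)$ is transitive. Otherwise, $M$ is a central product of $N$ and conjugate quasisimple groups $L_i$, and $\Irr(M|\theta)=\prod\Irr(NL_i|\theta)$. By Lemma \ref{an}(a), some $\alpha\in\Irr(NL_1|\theta)$ has $v(\alpha(1))\geq\mu(L_1)$. Let $X_1$ be its $N_G(L_1)$-orbit, define $X_i$ by conjugation, and take $X=\prod X_i$. The group induced by $N_G(L_i)$ on $X_i$ is solvable, as required.

Now choose $\varphi\in X$ with $\nu(G_\varphi/M)\leq\nu(G/M)$ and apply induction to $\varphi$.
\end{proof}

\section{Orbits}

Call $\Alt_n$ \emph{large} if $n\geq2c_2p$. Let $a(H)$ be the sum of $v(n!)$ over the large composition factors $\Alt_n$ of $H$, with multiplicity. Then
\begin{equation}\label{amu}
a(H)\leq8\mu(H).
\end{equation}
Put $c_3=4c_2+1$. We say that an action is \emph{$h$-small} if no orbit size is divisible by $p^{h+1}$. This property passes to normal subgroups, invariant subsets and equivariant images.

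We use two facts on a primitive group of degree $n$ not containing $\Alt_n$. Some coloring of the points with at most four colors has trivial stabilizer \cite{dol}, and two colors suffice if $n>32$ \cite{ser}.

\begin{lem}\label{colors}
A transitive permutation group $H$ has a coloring $f$ with at most $c_3$ colors such that $v(H_f)\leq a(H)$.
\end{lem}

\begin{proof}
We use induction on the degree, which we may assume exceeds $1$. Take a system of minimal blocks, of size $n>1$. Let $K$ be its kernel and let $Y$ be the primitive group induced on a block. By induction, there is a suitable coloring $\bar f$ of the set of blocks for $H/K$.

Suppose that $Y\geq\Alt_n$ and $\Alt_n$ is large. Then $K'$ is trivial or a subdirect product of copies of $\Alt_n$. So $K'\cong\Alt_n^r$ and $K$ embeds in $\Sym_n^r$ for some $r\geq0$. Hence $v(K)\leq a(K)$, and we give each point the color of its block.

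Otherwise, some coloring of a block with exactly $j<c_3$ colors has a $p'$-group as its stabilizer in $Y$. Indeed, if $Y\geq\Alt_n$ then $n<4c_2(p-1)$, and we use color classes of size less than $p$. By changing the set of colors, we obtain $\binom{c_3}{j}\geq c_3$ such colorings in different $Y$-orbits. Use $c_3$ of them to color the blocks as prescribed by $\bar f$. For the resulting $f$, the group $H_f$ fixes $\bar f$ and $K_f$ is a $p'$-group.
\end{proof}

\begin{lem}\label{subsets}
Let $H$ be a transitive permutation group whose action on subsets is $h$-small. Then there is $N\trianglelefteq H$, with Sylow $p$-subgroups of bounded derived length, such that $v(H/N)\leq2h+a(H)$.
\end{lem}

\begin{proof}
We may assume that the degree is at least $c_3$. In a maximal chain of block systems, let $\Sigma_0$ be the coarsest with blocks of size less than $c_3$, and let $\Sigma_1$ be the next. Let $K_0\leq K_1$ be their kernels. Given a subset $\Delta$, color each $X\in\Sigma_1$ with $\min\{|X\cap\Delta|,c_3-1\}$. Every coloring of $\Sigma_1$ with $c_3$ colors arises in this way. So $v(H/K_1)\leq h+a(H/K_1)$, by Lemma \ref{colors}.

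Let $Y$ be the primitive group, of degree $n$, induced on the $\Sigma_0$-blocks inside a $\Sigma_1$-block. If $n\leq32$, or if $Y\geq\Alt_n$ and $\Alt_n$ is not large, take $N=K_1$. Otherwise take $N=K_0$. If $Y\geq\Alt_n$, then $v(K_1/K_0)\leq a(K_1/K_0)$ as before. In the remaining case, some union of $\Sigma_0$-blocks has stabilizer $K_0$ in $K_1$, so $v(K_1/K_0)\leq h$.
\end{proof}

\begin{lem}\label{linear}
Let $V$ be a faithful irreducible $\mathbb F_pH$-module on which the action is $h$-small. Write $V=W_1\oplus\dots\oplus W_n$, where $H$ permutes the $W_i$ and the group $H_i$ induced on $W_i$ by its stabilizer is primitive. Then there is a nonempty family $\mathcal N$ of normal subgroups of $H$ such that:
\begin{enumerate}
\item[(a)] $v(H/N)\leq\min\{2h+a(H),\dim V\}$ for every $N\in\mathcal N$;
\item[(b)] if $P$ is a $p$-subgroup of $\bigcap_{N\in\mathcal N}N$, then $P^{(c_4)}$ stabilizes each $W_i$ and acts on it as a subgroup of $E(H_i)$.
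\end{enumerate}
\end{lem}

\begin{proof}
Let $K$ be the kernel of the action on $\{W_1,\dots,W_n\}$. Taking supports of vectors shows that the action of $H/K$ on subsets is $h$-small. The preimage of the subgroup given by Lemma \ref{subsets} is our first member of $\mathcal N$. It satisfies (a), as $v(n!)\leq n$.

Every normal subgroup of $H_1$ is homogeneous on $W_1$, and $O_p(H_1)=1$. We consider two kinds of normal subgroups $X$ of $H_1$, each with a parameter $t$. The first is the product of a conjugacy class of $t$ components. The second is a critical subgroup of $O_r(H_1)>1$, for a prime $r$ (Theorem 5.3.11 of \cite{gor}). In this case $Z(X)$ is cyclic, $X/Z(X)$ is elementary abelian of order $r^{2t}$, and a $p$-element centralizing $X$ centralizes $O_r(H_1)$.

Let $U$ be an irreducible $X$-submodule of $W_1$, which is faithful. Let $\mathbb F_q=\operatorname{End}_X(U)$, and let $Y$ be the normalizer of $X$ in $\GL_{\mathbb F_p}(U)$. By homogeneity, $Y$ induces every automorphism of $X$ that $H_1$ does.

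For the first kind, $U$ is a tensor product over $\mathbb F_q$ of $t$ absolutely irreducible modules of the same dimension $u\geq2$. So $|Y|\leq t!\,q^{tu^2+1}$, and we put $\delta=u^{t-1}/4$. For the second kind, $|U|=q^{r^t}$ and $|Y|\leq q|\Aut(X)|\leq q^2r^{6t^2}$, and we put $\delta=r^t/4$.

We claim that $|U:C_U(g)|\geq q^\delta$ for $1\neq g\in Y$. This is clear if $g$ centralizes $X$, for then $g$ is a scalar. Otherwise, some commutator $z=[g,x]$ or $z=[g,x,x']$, with $x,x'\in X$, is a nontrivial element of a single component (first kind) or of $Z(X)$ (second kind). Then $|U:C_U(z)|\geq q^{4\delta}$. Since $z$ is a product of at most four conjugates of $g^{\pm1}$, the claim follows.

There is an absolute constant $t_0$ such that $2c_3|Y|\leq q^\delta$ whenever $t\geq t_0$. Suppose that $t\geq t_0$. Then at least half of the vectors of $U$ lie in regular $Y$-orbits, and there are at least $c_3$ such orbits. An element of $H_1$ taking a nonzero vector of $U$ into $U$ stabilizes $U$. Hence these vectors lie in at least $c_3$ different $H_1$-orbits, and their stabilizers in $H_1$ centralize $X$.

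Let $N_X\trianglelefteq H$ consist of the elements of $K$ whose image in each $H_i$ centralizes the subgroup corresponding to $X$. A vector with all its coordinates conjugate to regular vectors of $U$ has its $K$-stabilizer in $N_X$. So $v(K/N_X)\leq h$. Since $H_1$ has at least $c_3$ orbits on $W_1$, Lemma \ref{colors} gives $v(H/K)\leq h+a(H)$. As $|Y|<|U|$, we also have $v(H/N_X)\leq n(v(Y)+1)\leq\dim V$. We put all these $N_X$ in $\mathcal N$.

Let $P$ be as in (b). A bounded term of its derived series lies in $K$. The image of this term in $H_1$ centralizes every $X$ with $t\geq t_0$. Now let $t<t_0$. For the first kind, $p$-subgroups of $\Out(X)$ have bounded derived length. For the second kind, $p$-subgroups of $\Aut(X)$ embed in $\Aut(Z(X))\times\GL_{2t}(r)$, so they too have bounded derived length. Thus, for a suitable $c_4$, the image of $P^{(c_4)}$ centralizes the Fitting subgroup of $H_1$ and induces inner automorphisms on $E(H_1)$. The centralizer of $F^*(H_1)$ is a $p'$-group, so this image lies in $E(H_1)$. The same applies to each $H_i$.
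\end{proof}

\section{Proof of Theorem A}

A block $B$ of $G$ is \emph{reduced} if it covers a unique block $b_N$ of each $N\trianglelefteq G$, and $N\leq Z(G)O_p(G)$ whenever $b_N$ is nilpotent. By the theorems of Fong--Reynolds and K\"ulshammer--Puig, every block is Morita equivalent, over a complete discrete valuation ring, to a reduced block with isomorphic defect groups (Proposition 6.1 of \cite{el}). Such an equivalence preserves heights.

Until Theorem \ref{key}, let $B$ be a reduced block of $G$ with defect group $D$. Then $D\cap N$ is a defect group of $b_N$. Write
$$Z=O_{p'}(G)\leq Z(G),\quad R=O_p(G),\quad E=E(G),\quad F=F^*(G)=ZRE.$$
By the Frattini argument, $F_0=FC_G(D\cap F)$ is normal in $G$.

For a component $L$, let $b_L$ be the block covered by $b_E$. It is not nilpotent, since otherwise the block of the product of the conjugates of $L$ would be nilpotent. In particular, its defect group $D\cap L$ is not central in $L$. Hence $F_0$ normalizes every component. Since $C_G(D\cap F)$ centralizes $ZR$ and $C_G(F)\leq F$, it follows that $F_0/F$ is solvable.

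\begin{lem}\label{up}
Let $F\leq N\trianglelefteq G$.
\begin{enumerate}
\item[(a)] If $F_0\leq N$, then $B$ is the only block covering $b_N$.
\item[(b)] $DN/N\in\Syl_p(G/N)$.
\item[(c)] Let $\Psi$ be a character of $DN$ such that all constituents of $\Psi_N$ lie in $b_N$. Then some $\chi\in\Irr(B)$ lies over a constituent of $\Psi_N$ and has $v(\chi(1))\leq v(\Psi(1))$.
\end{enumerate}
\end{lem}

\begin{proof}
If $F_0\leq N$, then $C_G(D\cap N)\leq N$. So (a), and (b) in this case, follow from Theorem 15.1 of \cite{alp}. If $N_1/N_0$ is a $p$-chief factor of $G$, then $b_{N_1}$ is the only block of $N_1$ covering the invariant block $b_{N_0}$, so $N_1\leq DN_0$. Since $F_0/F$ is solvable, (b) follows in general.

We prove (c) by induction on $|G:N|$. If $F_0\leq N$, then by (a) and (b) some constituent of $\Psi^G$ will do. Otherwise, take a chief factor $N_1/N$ of $G$ inside $F_0N/N$. It is an abelian $r$-group. If $r=p$, then $DN_1=DN$, and we apply induction to $N_1$ and $\Psi$. If $r\neq p$, then the restriction of $\Psi^{DN_1}$ to $N_1$ is $(\Psi_N)^{N_1}$. This is invariant under multiplication by the $r$-group $\Irr(N_1/N)$, which is transitive on the blocks of $N_1$ covering $b_N$. So the part of $\Psi^{DN_1}$ lying over $b_{N_1}$ has degree $\Psi(1)$ times a power of $r$. We apply induction to it.
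\end{proof}

Define $M\trianglelefteq G$ by $M/R=(ZR/R)\,E(G/R)$. Note that $F\leq M$.

\begin{lem}\label{bottom}
We have $\dl(D\cap M)\leq(c_1+1)|\hts(B)|$.
\end{lem}

\begin{proof}
Use bars for $G/R$. By Theorem 9.9 of \cite{nav}, $B$ dominates a block of $\bar G$ with defect group $\bar D$. This block covers a $\bar D$-invariant block $b$ of $\bar M$ with defect group $\bar D\cap\bar M$, and $\Irr(b)\subseteq\Irr(b_M)$.

Let $\tilde M$ be the direct product of $Z$ and the components $L$ of $\bar G$. These components have $p'$-centers, since $O_p(\bar G)=1$. So $\bar M=\tilde M/K$ for a central $p'$-subgroup $K$. The block $b$ corresponds to the product of some $\lambda\in\Irr(Z)$ and blocks $b(L)$. Its defect group is the direct product of their defect groups $Q_L$. By Lemma \ref{taketa}, it suffices to show that $\dl(Q_L)\leq c_1|\hts(B)|$ for each $L$.

In each $\bar D$-orbit of components, choose a representative $L$. Put $P=N_{\bar D}(L)$ and $n_L=|\bar D:P|$, and choose $\beta_L\in\Irr(L_P)$ over some $\alpha_L\in\Irr(b(L))$. Inflate $\beta_L$ to $\tilde M\rtimes P$ and tensor induce it to $\tilde M\rtimes\bar D$. Let $\Psi$ be the product of these characters and the inflation of $\lambda$.

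The constituents of $\Psi_{\tilde M}$ lie in $b$ and have degree $\prod\alpha_L(1)^{n_L}$. In particular, $K\leq\Ker\Psi$. The normal subgroup $O_p(\tilde M\rtimes\bar D)$ centralizes $\tilde M$ and maps trivially to each $L_P$, so it also lies in $\Ker\Psi$. The kernel of $\tilde M\rtimes\bar D\to\bar M\bar D$ is the direct product of $K$ and a normal $p$-subgroup. Hence $\Psi$ is a character of $DM$. By Lemma \ref{up}(c), there is $\chi\in\Irr(B)$ over a constituent of $\Psi_M$ with
$$\sum n_Lv(\alpha_L(1))\leq v(\chi(1))\leq\sum n_Lv(\beta_L(1)).$$

For any orbit we can arrange that $\beta_L(1)=\alpha_L(1)$. Indeed, the defect groups of the block of $L_P$ covering $b(L)$ supplement $L$, so its height zero characters restrict irreducibly to $L$. Make this choice on all orbits but one. On the remaining orbit, let $\beta_L$ run over the $m$ characters of Theorem \ref{qs}. The resulting characters $\chi$ have $m$ different heights. Thus $\dl(Q_L)\leq c_1m\leq c_1|\hts(B)|$.
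\end{proof}

\begin{lem}\label{small}
Let $h=\max\hts(B)$. The actions of $G$ on $\Irr(R/\Phi(R))$ and on the subsets of the set of components of $G$ are $h$-small. Moreover, $a(G/F)\leq8h$.
\end{lem}

\begin{proof}
Every $\theta\in\Irr(b_F)$ lies under a character of $B$. By Lemma \ref{up}(b), this character has height at least $v(|G:G_\theta|)$. So the action on $\Irr(b_F)$ is $h$-small. Each irreducible character of $R$ lies under some such $\theta$, and $\theta_R$ is homogeneous. The first assertion follows.

For a component $L$, let $\mathcal A_L$ be the set of characters of $b_L$ that are trivial on $O_p(L)$. These form a block of $L/O_p(L)$, which is not nilpotent because $b_L$ is not and $O_p(L)$ is central. By \cite{ot}, a block whose characters all have the same degree has abelian defect groups and inertial index $1$, and so is nilpotent. Hence $N_G(L)$ has at least two orbits on $\mathcal A_L$. As $F$ is a central product, the characters of $b_F$ trivial on $R$ form a $G$-set isomorphic to $\prod_L\mathcal A_L$. Choose one $N_G(L)$-orbit $X_L\subset\mathcal A_L$ for each $L$, compatibly with conjugation. Then $(\alpha_L)\mapsto\{L\mid\alpha_L\in X_L\}$ is an equivariant map onto the subsets of the set of components. This proves the second assertion.

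For $N\trianglelefteq G$ and $\theta\in\Irr(N)$, put $\tau(\theta)=d(\theta)+\nu(G_\theta/N)$. Applying Lemma \ref{stab} to $G/F$ acting on $\prod X_L$, we find $\theta\in\Irr(b_F)$ with
\begin{equation}\label{tau}
\tau(\theta)\leq v(D\cap F)+\nu(G/F)=v(D)-\mu(G/F).
\end{equation}

Suppose that $N_1/N$ is an abelian chief factor of $G$ and $\theta\in\Irr(b_N)$. Let $T=G_\theta N_1$ and $X=\Irr(b_{N_1})\cap\Irr(N_1|\theta)$. This set is nonempty and $T$-invariant, and the stabilizer of $b_{N_1}$ in $\Irr(N_1/N)$ is transitive on it. Also $G_\varphi\leq T$ for $\varphi\in X$. By Lemma \ref{stab}, we can choose $\varphi\in X$ with
$$\nu(G_\varphi/N_1)\leq\nu(T/N_1)=\nu(G_\theta/N)-v((N_1)_\theta/N).$$
Since $d(\varphi)\leq d(\theta)+v((N_1)_\theta/N)$, we get $\tau(\varphi)\leq\tau(\theta)$.

As $F_0/F$ is solvable, some character of $b_{F_0}$ therefore satisfies \eqref{tau}. By Theorem \ref{alt} and Lemma \ref{up}(a), some $\chi\in\Irr(B)$ has $d(\chi)\leq v(D)-\mu(G/F)$. So $\mu(G/F)\leq h$, and \eqref{amu} completes the proof.
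\end{proof}

We can now carry out the inductive step.

\begin{thm}\label{key}
Let $B$ be any block, with defect group $D$ and largest height $h$. Then some group has a block $B_1$, with defect group $D_1$, such that $\hts(B_1)\subseteq\hts(B)$,
$$\dl(D)\leq\dl(D_1)+c_5|\hts(B)|\qquad\text{and}\qquad v(D_1)\leq\min\{10h,\,v(D)/2\}.$$
\end{thm}

\begin{proof}
We may assume that $B$ is reduced and $D>1$, and we keep the notation above. By Lemma \ref{small}, Lemma \ref{subsets} applies to the action of $G$ on each conjugacy class $\Omega$ of components. Likewise, Lemma \ref{linear} applies to the action on each composition factor $V$ of $\Irr(R/\Phi(R))$. Let $\mathcal N$ be the set of preimages in $G$ of all the normal subgroups so obtained. It is nonempty.

Let $N\in\mathcal N$. Then $F_0\leq N$ and $v(G/N)\leq2h+8h$. Also, $v(G/N)$ is at most $|\Omega|\leq v(D\cap E)$ or at most $\dim V\leq v(R)$. So $v(G/N)\leq v(D\cap N)$, and by Lemma \ref{up}(b),
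$$v(DN/N)=v(G/N)\leq\min\{10h,\,v(D)/2\}.$$
Let $\theta\in\Irr(b_N)$ lie under a height zero character of $B$. By Lemma \ref{up}(b), $v(\theta(1))=v(|G:D|)$. By Lemma \ref{up}(a), every $\chi\in\Irr(G|\theta)$ lies in $B$, with height $v(\chi(1)/\theta(1))$. So Lemma \ref{triple} gives a block with defect group isomorphic to $DN/N$ whose heights lie in $\hts(B)$. Let $B_1$ be this block, for an $N\in\mathcal N$ with $\dl(DN/N)$ as large as possible.

Let $P=D\cap\bigcap_{N\in\mathcal N}N$, so that $\dl(D/P)=\dl(D_1)$. By Lemma \ref{bottom}, it remains to show that a bounded term of the derived series of $P$ lies in $M$.

Let $T\trianglelefteq G$ consist of the elements of $EC_G(E)$ that, for every $V$, stabilize each summand $W_i$ of Lemma \ref{linear} and act on it as an element of $E(H_i)$. By Lemma \ref{subsets}, a bounded term of the derived series of $P$ normalizes every component, so a further bounded term lies in $EC_G(E)$. By Lemma \ref{linear}(b), a bounded term lies in $T$. We finish by showing that $T'\leq M$.

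We have $F\leq T$, so $T=ET_0$, where $T_0=C_T(E)$. The kernel of the action of $T_0$ on all the modules $V$ induces a $p$-group of automorphisms of $R$ and centralizes $ZE$. Since $C_G(F)\leq ZR$ and $Z$ is central, this kernel is nilpotent, and so it equals $ZR$. Therefore $T_0/ZR$ is a subdirect product of normal subgroups of the groups $E(H_i)$. Modulo its center, such a group is a direct product of nonabelian simple groups. So $(T_0/ZR)'=E(T_0/ZR)$. As $Z$ is central, this is the image of $E(T_0/R)\leq E(G/R)$. Hence $T'\leq M$, as wanted.
\end{proof}

\begin{proof}[Proof of Theorem A]
We show by induction on $k=|\hts(B)|$ that $\dl(D)\leq5c_5k^2$. Let $h=\max\hts(B)$. If $k=1$, then $h=0$, so $D_1=1$ in Theorem \ref{key} and we are done.

If $k>1$, apply Theorem \ref{key} five times. We obtain a block $B_5$ with $\hts(B_5)\subseteq\hts(B)$, whose defect group $D_5$ satisfies
$$\dl(D)\leq\dl(D_5)+5c_5k\qquad\text{and}\qquad v(D_5)\leq10h/16<h.$$
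Heights in $B_5$ are at most $v(D_5)$, so $h\notin\hts(B_5)$. By induction, $\dl(D)\leq5c_5(k-1)^2+5c_5k\leq5c_5k^2$.
\end{proof}

\section{Applications to $p$-parts of degrees and codegrees}

\begin{proof}[Proof of Corollaries B and C]
Corollary C follows by applying Theorem A to the block given by Lemma \ref{triple}. Corollary B is the case $N=1$.
\end{proof}

In general, the $p$-parts of degrees and codegrees do not determine one another, because the kernels vary. The theorem of Moret\'o and Rizo provides a large family of characters with a common kernel.

\begin{proof}[Proof of Corollary D]
By Theorem A of \cite{mr}, there is $\xi\in\Irr(G)$ of $p'$-degree with $\Ker\xi\leq O_{p',p}(\Sol(G))$. Codegrees of quotients are codegrees of $G$. So we may assume that $\xi$ is faithful, and bound the derived length of a Sylow $p$-subgroup of $G$.

Let $N$ be the socle of $G$ and let $\theta\in\Irr(N)$ lie under $\xi$. If $\chi\in\Irr(G|\theta)$, then $\chi_N$ and $\xi_N$ have the same constituents. Thus $\chi$ is faithful and $\cod(\chi)=|G|/\chi(1)$. By Corollary C, the Sylow $p$-subgroups of $G/N$ have derived length at most $Ck^2$.

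It remains to consider a nonabelian minimal normal subgroup $S^n$ of $G$ of order divisible by $p$. The principal block of $G/C_G(S^n)$ is reduced, with $R=1$ and $M\cong S^n$. Let $Q\in\Syl_p(S)$. The proof of Lemma \ref{bottom} gives $m\geq\dl(Q)/c_1$ characters of this quotient whose degrees have different $p$-parts. At most one of the intervals $I(\beta_i)$ contains $0$. So at least $m-1$ of these characters are nontrivial on $M$, and hence faithful. Therefore $m-1\leq k$ and $\dl(Q)\leq c_1(k+1)$. The result follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{alp} J. L. Alperin, \emph{Local Representation Theory}, Cambridge University Press, 1986.

\bibitem{ag} M. Aschbacher, R. Guralnick, Some applications of the first cohomology group, J. Algebra 90 (1984), 446--460.

\bibitem{bmm} M. Brou\'e, G. Malle, J. Michel, Generic blocks of finite reductive groups, Ast\'erisque 212 (1993), 7--92.

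\bibitem{cab} M. Cabanes, Local structure of the $p$-blocks of $\tilde S_n$, Math. Z. 198 (1988), 519--543.

\bibitem{ce94} M. Cabanes, M. Enguehard, On unipotent blocks and their ordinary characters, Invent. Math. 117 (1994), 149--164.

\bibitem{ce99} M. Cabanes, M. Enguehard, On blocks of finite reductive groups and twisted induction, Adv. Math. 145 (1999), 189--229.

\bibitem{cs} M. Cabanes, B. Sp\"ath, Equivariance and extendibility in finite reductive groups with connected center, Math. Z. 275 (2013), 689--713.

\bibitem{car} R. W. Carter, \emph{Finite Groups of Lie Type}, Wiley, 1985.

\bibitem{dol} S. Dolfi, Orbits of permutation groups on the power set, Arch. Math. 75 (2000), 321--327.

\bibitem{el} C. W. Eaton, M. Livesey, Donovan's conjecture and extensions by the centralizer of a defect group, J. Algebra 582 (2021), 157--176.

\bibitem{eng} M. Enguehard, Vers une d\'ecomposition de Jordan des blocs des groupes r\'eductifs finis, J. Algebra 319 (2008), 1035--1115.

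\bibitem{gm} M. Geck, G. Malle, \emph{The Character Theory of Finite Groups of Lie Type: A Guided Tour}, Cambridge University Press, 2020.

\bibitem{gms} E. Giannelli, J. M. Mart\'inez, A. A. Schaeffer Fry, Character degrees in blocks and defect groups, J. Algebra 594 (2022), 170--193.

\bibitem{gw} D. Gluck, T. R. Wolf, Brauer's height conjecture for $p$-solvable groups, Trans. Amer. Math. Soc. 282 (1984), 137--152.

\bibitem{gor} D. Gorenstein, \emph{Finite Groups}, Harper and Row, 1968.

\bibitem{hum} J. E. Humphreys, Defect groups for finite groups of Lie type, Math. Z. 119 (1971), 149--152.

\bibitem{isa} I. M. Isaacs, \emph{Character Theory of Finite Groups}, Academic Press, 1976.

\bibitem{ik} I. M. Isaacs, G. Knutson, Irreducible character degrees and normal subgroups, J. Algebra 199 (1998), 302--326.

\bibitem{jam} G. D. James, On the minimal dimensions of irreducible representations of symmetric groups, Math. Proc. Cambridge Philos. Soc. 94 (1983), 417--424.

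\bibitem{km} R. Kessar, G. Malle, Quasi-isolated blocks and Brauer's height zero conjecture, Ann. of Math. 178 (2013), 321--384.

\bibitem{ls} M. W. Liebeck, A. Shalev, Diameters of finite simple groups: sharp bounds and applications, Ann. of Math. 154 (2001), 383--406.

\bibitem{mal} G. Malle, Extensions of unipotent characters and the inductive McKay condition, J. Algebra 320 (2008), 2963--2980.

\bibitem{mnst} G. Malle, G. Navarro, A. A. Schaeffer Fry, P. H. Tiep, Brauer's height zero conjecture, Ann. of Math. 200 (2024), 557--608.

\bibitem{mor} A. Moret\'o, Heights of characters and defect groups, in \emph{Finite Groups 2003}, de Gruyter, 2004, 267--273.

\bibitem{mor04} A. Moret\'o, Derived length and character degrees of solvable groups, Proc. Amer. Math. Soc. 132 (2004), 1599--1604.

\bibitem{sur} A. Moret\'o, The main problem of block theory: picky elements and subnormalizers, arXiv:2604.24565.

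\bibitem{mr} A. Moret\'o, N. Rizo, Kernels of $p'$-degree irreducible characters, arXiv:2105.05147.

\bibitem{mw} A. Moret\'o, T. R. Wolf, Orbit sizes, character degrees and Sylow subgroups, Adv. Math. 184 (2004), 18--36.

\bibitem{mur} M. Murai, Normal subgroups and heights of characters, J. Math. Kyoto Univ. 36 (1996), 31--43.

\bibitem{nav} G. Navarro, \emph{Characters and Blocks of Finite Groups}, Cambridge University Press, 1998.

\bibitem{nt} G. Navarro, P. H. Tiep, Characters of relative $p'$-degree over normal subgroups, Ann. of Math. 178 (2013), 1135--1171.

\bibitem{ot} T. Okuyama, Y. Tsushima, Local properties of $p$-block algebras of finite groups, Osaka J. Math. 20 (1983), 33--41.

\bibitem{ols} J. B. Olsson, \emph{Combinatorics and Representations of Finite Groups}, Universit\"at Essen, 1993.

\bibitem{ruh} L. Ruhstorfer, The Alperin--McKay conjecture for the prime $2$, Ann. of Math. 201 (2025), 379--457.

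\bibitem{ser} \'A. Seress, Primitive groups with no regular orbits on the set of subsets, Bull. London Math. Soc. 29 (1997), 697--704.

\end{thebibliography}

\end{document}
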